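# A Near-Optimal Approximation Algorithm for Edge-Disjoint Paths with Constant Congestion

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Edge-Disjoint Paths with Congestion problem (EDPwC) asks to connect as many as possible of $k$ demand pairs in an undirected $n$-vertex graph, so that no edge is used by more than $c$ paths. Chuzhoy and Li gave a polylogarithmic approximation for $c=2$, with a large exponent. We give a randomized $(\log n)^{1/(c+1)}(\log\log n)^{O(1)}$-approximation for every $2\le c\le\log\log n$, by rounding the multi-commodity flow relaxation. For congestion $2$ the ratio is $(\log n)^{1/3+o(1)}$. For every constant $c\ge2$, the exponent $1/(c+1)$ matches both the integrality gap and the hardness of approximation proved by Andrews et al.

## 1 Introduction

An instance of EDPwC consists of an undirected $n$-vertex graph $G$, demand pairs $(s_1,t_1),\dots,(s_k,t_k)$, and an integer $c$. We wish to connect many pairs by paths, using each edge at most $c$ times. The standard relaxation sends $x_i\le1$ flow units between $s_i$ and $t_i$, subject to unit edge capacities, and maximizes $\sum_ix_i$. We denote its value by $\mathsf{OPT}$. No routing with congestion $c$ connects more than $c\cdot\mathsf{OPT}$ pairs.

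For $c=1$ the integrality gap is $\Theta(\sqrt n)$ [GVY97, CKS06]. Randomized rounding gives a constant approximation once $c=\Omega(\log n/\log\log n)$ [RT87]. Building on work of Rao and Zhou [RZ10], Andrews [And10] obtained a polylogarithmic approximation with congestion $\operatorname{poly}\log\log n$. Chuzhoy [Chu16] reduced the congestion to $14$, and Chuzhoy and Li [CL12] to $2$. The last two ratios are $\operatorname{poly}\log k$. The exponent exceeds $20$ in [Chu16], and the parameters of [CL12] multiply out to an exponent of about $100$. We know of no sublogarithmic approximation for general graphs at any constant congestion.

The lower bounds are much smaller. For constant $c$, Andrews et al. [ACGKTZ10] proved an integrality gap of $\Omega\big((\log n/(\log\log n)^2)^{1/(c+1)}\big)$. They also ruled out a $(\log n)^{(1-\epsilon)/(c+1)}$-approximation for every $\epsilon>0$, unless $\mathsf{NP}\subseteq\mathsf{ZPTIME}(n^{\operatorname{poly}\log n})$.

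**Our results.** We show that the exponent in these lower bounds is the correct one.

**Theorem 1.** *There is an efficient randomized algorithm that, given an instance of EDPwC with $2\le c\le\log\log n$, w.h.p. routes at least*
$$\frac{\mathsf{OPT}}{(\log n)^{1/(c+1)}\,(\log\log n)^{O(1)}}$$
*demand pairs with congestion at most $c$.*

**Corollary 1.** *For every constant $c\ge2$, the integrality gap for congestion $c$ is $(\log n)^{1/(c+1)}$ up to a $(\log\log n)^{O(1)}$ factor. Unless $\mathsf{NP}\subseteq\mathsf{ZPTIME}(n^{\operatorname{poly}\log n})$, the best efficiently achievable ratio is $(\log n)^{1/(c+1)\pm o(1)}$.*

Like the lower bounds, our ratio is expressed in terms of $n$. We do not know how to replace $n$ by $k$. When $\log k$ is a small enough power of $\log n$, the guarantee of [CL12] remains better, and one can run both algorithms.

We now describe the proof informally. The algorithms of [Chu16, CL12] replace the fractional solution by an embedded expander. We instead sample paths from the fractional solution at rate $\epsilon$, and repair them where they collide. Collisions of $c+1$ paths have density about $\epsilon^{c+1}$. Detouring around them costs one flow-cut gap, so the detours fit when $\epsilon^{c+1}\log n$ is small. This is the source of the exponent.

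For this to work, the used edges must never take a large share of an important cut, although one path may cross a cut many times. We show that shortest paths, under slightly inflated lengths, are spectrally thin, so matrix concentration applies to them. The reference matrix is built from a hierarchical decomposition, an idea we take from Anari and Oveis Gharan [AO15]. The argument also needs small sets to expand. We obtain this by replacing well-linked clusters of polylogarithmic boundary with expanders. Contracting such clusters goes back to [And10], and the loop that improves the clustering whenever routing fails follows [Chu16, CL12]. To keep the congestion at exactly $c$, we prove a new routing theorem for a single cluster.

**Organization.** Section 2 collects known tools, and Section 3 states the two main technical theorems. Section 4 derives Theorem 1 from them. Sections 5 and 6 contain the rounding algorithm. The theorem on clusters is proved in Appendix A, and Appendix B lists the parameters.

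## 2 Preliminaries

We assume that $n$ is large, and set $\lambda=\log n$. We write $\hat O(x)$ for $x\cdot(\log\log n)^{O(1)}$. Let $\eta=\lambda^{-10}$ and $\gamma=\lambda^{-C_0}$, for a large constant $C_0$. Factors $\hat O(1)$ may depend on $C_0$, but they are at most $\lambda$. Hence the exponents in our bounds $\lambda^{O(1)}$ do not depend on $C_0$. We choose $C_0$ so that every bound $\lambda^{O(1)}\gamma$ below is at most $\eta$. "W.h.p." means with probability $1-n^{-C}$, for any desired constant $C$. Spectral quantities are computed to polynomial precision.

As in [CL12, Section 2], we may assume that $G$ is connected with maximum degree $4$, and that each terminal has degree $1$ and belongs to one pair. This increases the size polynomially and changes $\mathsf{OPT}$ by at most a constant factor. Fix a fractional solution of value $F=\sum_ix_i$, and give $s_i$ and $t_i$ weight $x_i$.

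We use the following form of the Chuzhoy–Li theorem.

**Theorem 2** ([CL12, Theorem 1 and Appendix B]). *One can efficiently route $\Omega(\mathsf{OPT}/\operatorname{poly}\log k)$ pairs with congestion $2$, w.h.p.*

**Grouping.** Suppose the vertices of a connected graph have weights at most $p$, with total at least $p$. Then they can be partitioned into groups of weight between $p$ and $3p$, spanned by edge-disjoint trees [CL12, Theorem 2].

**Well-Linkedness.** The *ports* of a cluster $S\subseteq V(G)$ are the terminals in $S$ and the edges leaving $S$. Such an edge has weight $1$ and is located at its endpoint in $S$. Let $\mathrm{wt}(X)$ be the weight of the ports located in $X\subseteq S$, and let $z(S)=\mathrm{wt}(S)$. The cluster is *$\alpha$-well-linked* if $G[S]$ is connected and $|E(X,S\setminus X)|\ge\alpha\min\{\mathrm{wt}(X),\mathrm{wt}(S\setminus X)\}$ for all $X\subseteq S$.

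**Lemma 1.** *For some $\alpha=1/\hat O(1)$, any $S\subsetneq V(G)$ with $z(S)\le\gamma^{-2}$ can be efficiently partitioned into $\alpha$-well-linked clusters, each of port weight at most $z(S)$, with total port weight $O(z(S))$.*

This is the standard well-linked decomposition [CKS05]: keep splitting along cuts of sparsity below $1/(100\log\gamma^{-2})$, and charge the new ports to the lighter side. Grouping moves the weight to $O(z(S))$ vertices and changes the weight of each side of a cut with $b$ edges by $O(b)$. So an $O(\log z(S))$-approximation for sparsest cut finds these cuts.

**Flows and Cuts.** In a capacitated graph $H$, let $d_H(X)$ be the capacity of the cut $X$. For edge lengths $\ell$, let $\operatorname{vol}(\ell)=\sum_e\operatorname{cap}(e)\ell(e)$. A *demand* $D$ is a nonnegative weighting of vertex pairs, and $D(X)$ is the weight of the pairs separated by $X$.

**Theorem 3** ([LLR95]). *If $D(X)\le d_H(X)$ for all $X$, then for all lengths $\ell$ we have $\sum D(u,v)\operatorname{dist}_\ell(u,v)\le O(\log|V(H)|)\operatorname{vol}(\ell)$.*

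**Theorem 4** ([Räc02, HHR03]). *One can efficiently compute a laminar family $\mathcal S$ of depth $O(\log|V(H)|)$, containing $V(H)$ and all singletons, and a number $q_T=\operatorname{poly}\log|V(H)|$, with the following property. If $D(S)\le d_H(S)$ for all $S\in\mathcal S$, then $D(X)\le q_Td_H(X)$ for all $X$.*

**Matrix Concentration.**

**Theorem 5.** *Let $M\succeq0$ be a fixed matrix of dimension $\operatorname{poly}(n)$, and let $X_1,X_2,\dots$ be a finite adapted sequence with $0\preceq X_t\preceq\xi M$. Then w.h.p. $\sum_tX_t\preceq2\sum_t\mathbf E_{t-1}X_t+O(\xi\lambda)M$.*

Indeed, after normalizing to $\xi M=I$, the trace of $\exp\big(\sum X_t-(e-1)\sum\mathbf E_{t-1}X_t\big)$ is a supermartingale [Tro11, Lemma 2.1]. Now apply Markov's inequality.

**Minors.** The graph $L\boxtimes K_2$ has two adjacent copies of each vertex of $L$, and copies of adjacent vertices are adjacent.

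**Theorem 6.** *There is an efficient randomized algorithm that, given a graph $J$ with at most $s$ vertices and edges, and a graph $L$ of treewidth at least $s\operatorname{poly}\log s$, finds a minor model of $J$ in $L\boxtimes K_2$.*

This combines three known results.

- In a graph of treewidth $\tau\ge w\operatorname{poly}(h,\log\tau)$, the strong path-of-sets theorem [CC16] finds $w$ disjoint paths and $h$ disjoint vertex sets. Each set contains one vertex from each path, such that these $w$ vertices are node-well-linked inside the set.
- Place the paths in the first copy of $L$, and play one round of the cut-matching game [KRV09] in the second copy of each set. With $h=O(\log^2w)$, this yields a $w$-vertex minor with degree at most $h$ and expansion $1/\operatorname{poly}\log w$.
- In such an expander one can efficiently find any graph of size $w/\operatorname{poly}\log w$ as a minor [CN19, Theorem 1.2].

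## 3 Algorithm Overview

The first technical theorem says that a small cluster can route any pairs of ports that obey a few capacity constraints.

**Theorem 7.** *Let $S$ be an $\alpha$-well-linked cluster with $z(S)\le\gamma^{-2}$. We can efficiently compute $O(1+z(S))$ sets of ports, called labels, such that:*

- *each label has weight $\hat O(1)$, and each port belongs to at least one and at most $O(1)$ labels;*
- *any list of pairs of ports in which each label is met by at most $c$ pairs can be efficiently routed in $G[S]$ with congestion $c$.*

The second theorem concerns an auxiliary graph.

**Definition 1.** A *host graph* is a connected graph $\Gamma$ with $\operatorname{poly}(n)$ vertices and maximum degree $\Delta=\hat O(1)$. Each terminal $s$ has a set $\Lambda(s)$ of $O(1)$ vertices, one of which is its *anchor*. We require that:

- for each vertex $r$, the terminals $s$ with $r\in\Lambda(s)$ have total weight $\hat O(1)$;
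- all pairs can simultaneously send $x_i$ flow units between their anchors, with vertex congestion $\hat O(1)$.

A *route* for pair $i$ is a walk $P$ between its anchors. It *occupies* $N[P]\cup\Lambda(s_i)\cup\Lambda(t_i)$, where $N[\cdot]$ denotes the closed neighborhood in $\Gamma$.

Write $V=V(\Gamma)$ and $d=d_\Gamma$. Given $\beta=1/\hat O(1)$, call $X\subseteq V$ *sparse* if $d(X)\le4/\gamma$ and $d(X)<\beta\min\{|X|,|V\setminus X|\}$.

**Theorem 8.** *There is an efficient randomized algorithm that, given $\beta$ and a host graph with $F>\gamma^{-2}$, w.h.p. returns one of the following:*

- *a sparse set; or*
- *routes for $F/\hat O(\lambda^{1/(c+1)})$ distinct pairs, with every vertex occupied by at most $c$ routes.*

## 4 Vertex Clusterings and Host Graphs

In this section we prove Theorem 1.

Suppose first that $F\le\gamma^{-2}$. Group the terminals into $O(F+1)$ edge-disjoint trees of weight at most $3$. For each pair of groups, keep one demand pair between them, and move all flow between the groups onto it along the trees. After scaling by $1/4$, we have a feasible flow of value $F/4$ on $O(F^2+1)$ pairs. Theorem 2 routes $F/\hat O(1)$ of them.

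Assume now that $F>\gamma^{-2}$. We maintain a partition of $V(G)$ into $\alpha$-well-linked clusters of port weight at most $\gamma^{-2}$, starting from singletons.

The graph $\Gamma$ has a vertex for every inter-cluster edge and for every label of every cluster. Let $V_S$ consist of the labels of $S$ and the edges leaving $S$, so that $|V_S|=O(z(S))$. Place a bounded-degree expander on $V_S$, and join every edge leaving $S$ to the labels containing it. Let $\Lambda(s)$ be the set of labels containing $s$. Inside each expander, the fractional solution induces a demand of $\hat O(1)$ per vertex, which can be routed with congestion $\hat O(\log|V_S|)=\hat O(1)$. So $\Gamma$ is a host graph.

Let $k_0=10\log(1/\gamma)$, and let $\beta$ be a small constant multiple of $1/k_0$. Apply Theorem 8.

**Case 1: we obtain routes.** Each route defines a walk between clusters, which we shorten to a simple path. In each cluster it visits, this path asks us to connect one pair of ports. The route occupies these inter-cluster edges and all labels of these ports. Theorem 7 therefore yields a routing in $G$ with congestion $c$.

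**Case 2: we obtain a sparse set $X$.** Let $b=d(X)$. Assign each cluster $S$ to the side containing the majority of $V_S$. By expansion, the minorities have total size $O(b)$. We thus obtain a cut of $G$ with $b'=O(b)$ edges, such that $\sum_S|V_S|\ge b/\beta-O(b)$ on each side.

Suppose that one side contains less than $k_0b'$ flow units whose paths lie entirely inside it. Its port weight is then $O(k_0b)\le\gamma^{-2}$, and we recluster it by Lemma 1. This reduces its share of $\sum_S|V_S|$ to $O(k_0b)<b/\beta-O(b)$. We rebuild $\Gamma$ and repeat, which can happen only polynomially often.

Otherwise we delete the $b'$ edges and the flow through them, and solve each component recursively. Charge the lost flow to the side with less internal flow $F_1$. Each unit pays at most $\min\{1/k_0,\,O(1/\gamma)/F_1\}$. The value $F_1\ge1$ at least halves between successive charges to a unit, so each unit pays at most $1/2$ overall. Hence half of the flow survives, and Theorem 1 follows. ∎

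## 5 Escape Walks and Thin Paths

We now prepare for the proof of Theorem 8. Note that $|V|\ge F/\hat O(1)\ge8/\gamma$. Whenever we meet a sparse set, we return it.

### 5.1 Escape walks

The *lazy walk* on $Z\subseteq V$ follows each incident edge of $\Gamma[Z]$ with probability $1/(2\Delta)$, and otherwise stays put. Call $Z$ a *core* if $\Gamma[Z]$ has edge expansion at least $\lambda^{-6}$ and all $2t_0$-step transition probabilities are at most $\gamma$. Here $t_0=\hat O(1)$ is sufficiently large.

**Lemma 2.** *We can efficiently find either a sparse set, or disjoint cores and a flow of edge congestion $\lceil4/\beta\rceil$ in which every other vertex sends one unit to the cores.*

**Proof.** Start with no cores. If the flow does not exist, there is a nonempty set $X$ outside the cores with $d(X)\le\beta|X|/4$. We refine $X$ into pieces. Let $P$ be the lazy walk matrix of a piece $Z$.

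Suppose an entry of $P^{2t_0}$ exceeds $\gamma$. We argue as in [ABS10]. Some $v$ has $\|P^{t_0}1_v\|_2^2>\gamma$. So for some $s<t_0$, the vector $p=P^s1_v$ satisfies $\|Pp\|_2^2\ge\gamma^{1/t_0}\|p\|_2^2$ and $\|p\|_2^2>\gamma$. Its Rayleigh quotient for $I-P$ is at most $\ln(1/\gamma)/t_0$. The vector $\max\{p-\gamma/4,0\}$ has support at most $4/\gamma$ and at most twice this quotient. Cheeger's sweep gives a nonempty set of at most $4/\gamma$ vertices, with at most $\beta/8$ edges per vertex to the rest of $Z$. We discard this set.

Otherwise, if the spectral gap is below $\lambda^{-6}$, we split $Z$ along a Cheeger cut. Such splits cut $\hat O(\lambda^{-2})|X|$ edges in total. If neither operation applies, $Z$ is a new core, and we try the flow again.

If all of $X$ is discarded, the boundaries of the discarded sets sum to less than $\beta|X|$. Then one of these sets is sparse. ∎

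Make the flow acyclic, and stop it on reaching a core. Let $o(r)$ be $1$ plus the inflow of $r$, so $o(r)\le h$ for some $h=\hat O(1)$. From each $v$, follow the flow randomly, choosing edges in proportion to their flow. The inflow of $r$ is at most $(1-1/h)o(r)$. By induction on $s$, the expected number of these paths that are at $r$ after $s$ steps is at most $(1-1/h)^so(r)$. We condition each path to have length at most $\lambda^2$, which at most doubles this bound.

Fix $\lceil\lambda\rceil$ independent samples of this path for every $v$. For a core vertex the path is trivial. The *escape walk* $\omega_v$ is a uniformly random sample of $v$, followed by $2t_0$ lazy steps in the core it reaches. Let $\mu_v$ be the law of its endpoint. By the Chernoff bound, w.h.p.
$$\sum_v\mathbf E[\text{number of visits of }\omega_v\text{ to }r]=\hat O(1)\quad\text{for all }r.\tag{1}$$

An escape walk may be long, so we reserve its later part. The *old part* of a sample consists of its vertices from step $t_1$ onward. Let $\mathrm{Res}(v)$ be the closed neighborhood of the old parts of all samples of $v$. For a large enough $t_1=\hat O(1)$, the geometric decay gives
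$$\sum_v\Pr[r\in\mathrm{Res}(v)]\le\gamma\quad\text{for all }r.\tag{2}$$

A realization of $\omega_v$ is *legal* if $N[\omega_v]$ avoids $\mathrm{Res}(v')$ for all $v'\notin N[v]$. The vertex $v$ is *spoiled* if $\omega_v$ is illegal with probability more than $1/8$.

The *footprint* $\mathrm{fp}(\omega_v)$ is the closed neighborhood of the walk with the old part of its sample omitted. It contains $N[v]$ and has size $\hat O(1)$. The footprint of an edge $vw$ is $N[v]\cup N[w]$.

Let $\Pi$ be the matrix with entries $\pi(v,r)=\Pr[r\in\mathrm{fp}(\omega_v)]$. Its row and column sums are $\hat O(1)$, and $\pi(v,r)=1$ for $r\in N[v]$.

Call a nonnegative matrix $R$ *local* if its row and column sums are $\lambda^{O(1)}$, and
$$\sum_{u,v}R(u,v)\,|1_X(u)-1_X(v)|\le\lambda^{O(1)}d(X)\quad\text{for all }X.$$
Transposes and products of local matrices are local. By (1), $\Pi$ is local, since $X$ can separate $v$ from its footprint only if $\omega_v$ visits an endpoint of a cut edge.

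### 5.2 A norm for measuring density

For each edge $vw$, the *trip* from $v$ via $w$ consists of this edge and independent copies of $\omega_v$ and $\omega_w$. Its *ends* are the endpoints of the two walks. For $x\in\mathbb R^V$, and $y$ indexed by the core vertices, define the quadratic form
$$K_v(x,y)=\sum_{w\sim v}\ \mathbf E_{u\sim\mu_v,\,u'\sim\mu_w}(x_u-x_{u'})^2+\sum_{u\text{ in a core}}\mu_u(v)\,y_u^2.$$
For $f:V\to\mathbb R_{\ge0}$, let $K(f)=\sum_vf(v)K_v$. We write $K(f)(X)$ for its value at $(1_X,0)$. This is the $f$-weighted expected number of trips whose ends are separated by $X$.

Apply Theorem 4 to $\Gamma$. We may assume that no $S\in\mathcal S$ is sparse. View $\mathcal S$ as a tree with leaves $V$, and define
$$M_0(x,y)=\|y\|_2^2+\frac1{q_T}\min\sum_{S\ne V}d(S)\,(x_S-x_{\mathrm{parent}(S)})^2,$$
where the minimum is over the values at the inner nodes. Max-flow min-cut in the tree and Theorem 4 give $M_0(1_X,0)\le d(X)$. By (1), $K(1)(X)=\hat O(d(X))$.

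Let $M=K(1)+M_0$, and let $\|f\|$ be the least $\xi$ with $K(f)\preceq\xi M$. This quantity is monotone and subadditive, and $\|1\|\le1$. Each $\mu_v$ is a mixture of laws $\mu_u$ of core vertices. Therefore
$$K(f)(X)=\hat O(\|f\|\,d(X))\qquad\text{and}\qquad\mu_v(B)\le2\|1_B\|\tag{3}$$
for all $X,B\subseteq V$ and $v\in V$. By Theorem 5, an adapted sequence with $\|f_t\|\le\xi$ w.h.p. satisfies
$$\Big\|\sum_tf_t\Big\|\le2\Big\|\sum_t\mathbf E_{t-1}f_t\Big\|+O(\xi\lambda).\tag{4}$$

We bound the norm through scalar tests. A *class* $\tau$ is a core or a member of $\mathcal S$. For a core $Z$, let $a_Z(v)$ be the expected number of ends of trips from $v$ that lie in $Z$. For $S\in\mathcal S$, let $a_S(v)=K_v(1_S,0)$. Note that $\sum_\tau a_\tau(v)=\hat O(\lambda)$.

**Lemma 3.**

1. *If $\langle a_\tau,f\rangle\le L$ for all classes $\tau$, then $K(f)\preceq\lambda^{O(1)}\gamma L\,M_0$.*
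2. *For all $X$, $\ \sum_\tau\min\{a_\tau(X),a_\tau(V\setminus X)\}\le\lambda^{O(1)}d(X)$.*

**Proof.** For part 1, the $f$-weighted expected number of trip ends at any one vertex is at most $\gamma L$.

Let $S\in\mathcal S$. If $d(S)>4/\gamma$, then $K(f)(S)\le L\le\gamma L\,d(S)$. Otherwise the smaller side of $S$ has at most $d(S)/\beta$ vertices, so $K(f)(S)\le\gamma L\,d(S)/\beta$. Cauchy–Schwarz along tree paths, which have length $O(\lambda)$, now bounds the $x$-part of $K(f)$. For the $y$-part, a vertex $u$ of a core $Z$ has $\sum_vf(v)\mu_u(v)\le\gamma f(Z)\le\gamma L$.

For part 2, move each contribution to $a_\tau$ from the start of its trip to the corresponding end in $\tau$. Call the result $a'_\tau$. Each trip carries $O(\lambda)$ contributions. By (1), the sum in part 2 changes by $\hat O(\lambda)d(X)$.

Each core vertex now has mass $\hat O(1)$, so the cores contribute $\lambda^{O(1)}d(X)$ by their expansion. For $S\in\mathcal S$, consider the product demand $a'_S(u)a'_S(u')/a'_S(V)$. It puts at least half of $\min\{a'_S(X),a'_S(V\setminus X)\}$ across $X$. It crosses $S'\in\mathcal S$ only if $S'\subsetneq S$, and then by $O(a'_S(S'))=O(K(1)(S'))=\hat O(d(S'))$. Sum over the $O(\lambda)$ ancestors of $S'$ and apply Theorem 4. ∎

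In particular, $K_v\preceq\lambda^{O(1)}\gamma M_0$. So each function of total mass $\hat O(1)$ that we meet has norm at most $\eta$.

**Lemma 4.** *Each fixed vertex is spoiled with probability at most $\eta$. W.h.p., the indicator of the spoiled vertices has norm at most $\eta$.*

**Proof.** Let $I(v,v')$ be the probability over $\omega_v$, with all samples fixed, that $N[\omega_v]$ meets $\mathrm{Res}(v')$. The indicator that $v$ is spoiled is at most $8\sum_{v'\notin N[v]}I(v,v')$. Given the samples of $v$, this sum has expectation at most $\lambda^3\gamma$, by (2). This proves the first assertion.

There are $O(\Delta\lambda)$ bipartitions $(V_1,V_2)$ of $V$ such that, whenever $v'\notin N[v]$, one of them has $N[v]\subseteq V_1$ and $v'\in V_2$. Indeed, put each vertex in $V_2$ independently with probability $1/(\Delta+2)$, and repeat.

Fix one bipartition and the samples of $V_1$. These w.h.p. obey (1), and they determine $K_v$ whenever $N[v]\subseteq V_1$. The matrices $\sum_{v:N[v]\subseteq V_1}I(v,v')K_v$, for $v'\in V_2$, are then independent. Each is at most $\lambda^{O(1)}\gamma M_0$, because $|\mathrm{Res}(v')|=\lambda^{O(1)}$. Their expectations sum to at most $\lambda^3\gamma K(1)$. Apply Theorem 5 with $M_0$, and sum over the bipartitions. ∎

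### 5.3 Thin paths

Let $H$ be a multigraph on $Y\subseteq V$, with polynomially many edges and capacities in $[1/\operatorname{poly}(n),1]$. Call $H$ *faithful* if every $X\subseteq Y$ equals $\tilde X\cap Y$ for some $\tilde X\subseteq V$ with $d(\tilde X)=\hat O(d_H(X))$. A faithful graph is connected.

**Lemma 5.** *Let $H$ be faithful. Suppose each edge $e$ has a function $g_e\ge0$ on $V$, and the matrix $R(y,v)=\sum_{e\ni y}\operatorname{cap}(e)g_e(v)$ is local. Given lengths $\ell$ and $D>0$ with $\operatorname{vol}(\ell)\le D$, we can efficiently compute lengths $\ell'\ge\ell$ with $\operatorname{vol}(\ell')\le4D$ and the following property. In any supergraph of $(H,\ell')$ with nonnegative lengths, every shortest path $P$ satisfies*
$$\Big\|\sum_{e\in P\cap H}g_e\Big\|\le\eta.$$

**Proof.** Put $b_\tau(e)=\langle a_\tau,g_e\rangle$ and $\sigma_\tau=Ra_\tau$, which is a measure on $Y$. Ignore classes with $\sigma_\tau=0$. Locality, Lemma 3 and faithfulness give
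$$\sum_\tau\min\{\sigma_\tau(X),\sigma_\tau(Y\setminus X)\}\le\lambda^{O(1)}d(\tilde X)\le\lambda^{O(1)}d_H(X).$$

For given lengths, let $D_\tau(e)$ be the sum, over the two ends of $e$, of the expected distance to a vertex drawn in proportion to $\sigma_\tau$. Define
$$(T\ell)(e)=\frac1L\sum_\tau b_\tau(e)D_\tau(e).$$
Apply Theorem 3 to the sum of the product demands of the measures $\sigma_\tau$. It shows that $\operatorname{vol}(T\ell)\le\operatorname{vol}(\ell)/2$ for all lengths $\ell$, for a suitable $L=\lambda^{O(1)}$.

Let $\ell_0=\ell+D/|E(H)|$ and $\ell_{j+1}=\ell_0+T\ell_j$. Since $T$ is monotone, this sequence is nondecreasing. Its volumes are at most $4D$, so all lengths stay within a polynomial factor of $D$. Unless $T\ell_j\le2\ell_j$, some length doubles. Hence after polynomially many steps we reach $\ell'$ with $T\ell'\le2\ell'$.

Fix $\tau$, and consider the edges of $P\cap H$ with $D_\tau(e)\in[2^s,2^{s+1})$. Each has $\ell'(e)\ge b_\tau(e)2^s/(2L)$. The subpath from the first to the last of them is a shortest path, so its length is at most $4\cdot2^s$ by the triangle inequality. Their values $b_\tau(e)$ therefore sum to at most $8L$. There are $O(\lambda)$ relevant values of $s$, and Lemma 3 completes the proof. ∎

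### 5.4 The residual graph

Given a set $U\subseteq V$ of forbidden vertices, let $B$ consist of the spoiled vertices and all $v$ with $(\Pi1_U)(v)>1/8$. Let $Y=V\setminus B$. The *residual graph* $H_U$ on $Y$ has two kinds of edges:

- the edges of $\Gamma[Y]$, with capacity $1$;
- for each $v\in Y$, one edge for each legal realization of $\omega_v$ that ends in $Y$ and has footprint disjoint from $U$, with capacity equal to its probability.

Loops are dropped. Each $\omega_v$ has $n^{o(1)}$ realizations, each of probability $n^{-o(1)}$. All footprints of edges of $H_U$ avoid $U$.

**Lemma 6.** *There is $\theta_0=1/\hat O(1)$, with $\theta_0\le1/16$, such that $H_U$ is faithful whenever $\|1_B\|\le\theta_0$. In that case, for all lengths $\ell$ on $H_U$ and all $f\ge0$,*
$$\sum_vf(v)\sum_{w\sim v}\mathbf E_{u\sim\mu_v,\,u'\sim\mu_w}\big[1_{u,u'\in Y}\operatorname{dist}_\ell(u,u')\big]=\hat O\big(\lambda\|f\|\operatorname{vol}(\ell)\big).$$

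**Proof.** Given $X\subseteq Y$, choose $\tilde X$ with $\tilde X\cap Y=X$ that minimizes $d(\tilde X)$. Let $\phi$ equal $1_X$ on $Y$, and let $\phi(v)=\mu_v(\tilde X)$ on $B$. Thresholding $\phi$ at a random value shows that
$$d(\tilde X)\le\sum_{vw\in E(\Gamma)}|\phi(v)-\phi(w)|.$$
Let $p_{vw}$ be the probability that $\tilde X$ separates the ends of the trip from $v$ via $w$. We bound the terms in three groups.

- Edges inside $Y$ contribute at most $d_{H_U}(X)$ in total.
- An edge inside $B$ contributes at most $p_{vw}$.
- Let $v\in Y$ and $w\in B$. By (3), with probability at least $1/2$ the walk $\omega_v$ is legal, has footprint disjoint from $U$, and ends in $Y$. Condition on this event, and apply the triangle inequality through its endpoint. Then $|\phi(v)-\phi(w)|$ is at most $2p_{vw}$, plus twice the capacity of the edges of $H_U$ that come from $\omega_v$ and cross $X$.

Summing, and using (3),
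$$d(\tilde X)\le(1+2\Delta)\,d_{H_U}(X)+2K(1_B)(\tilde X)\le(1+2\Delta)\,d_{H_U}(X)+\hat O(\theta_0)\,d(\tilde X).$$
A small $\theta_0$ gives faithfulness. The demand in the second assertion puts at most $K(f)(\tilde X)=\hat O(\|f\|\,d_{H_U}(X))$ across $X$, so Theorem 3 applies. ∎

## 6 Proof of Theorem 8

Let $\kappa=(\log\log n)^{C_1}$ for a large constant $C_1$. No factor $\hat O(1)$ in this section depends on $\kappa$. Set
$$\epsilon=\frac{1}{\kappa\lambda^{1/(c+1)}},\qquad\theta=\kappa^{-1/2},\qquad k^*=2\lceil\epsilon F\rceil,\qquad m=\lceil6\log\lambda\rceil.$$
We first sample $k^*$ main paths. We then bound the density of the places where they are obstructed, and finally detour around these places.

### 6.1 Step 1: Sampling the Main Paths

Given lengths on the vertices, give each edge the sum of the lengths of its ends. Apply Lemma 5 to $H=\Gamma$, with $g_{vw}=\Pi\Pi^\top(1_v+1_w)$, and join the anchors of each pair by a shortest path. Each such path $Q$ satisfies $\|\Pi\Pi^\top1_Q\|\le\eta$, and hence $\|1_Q\|\le\eta$. By Definition 1, the $x_i$-weighted sum of the lengths of these paths is at most $\hat O(1)$ times the total vertex length.

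Use this as the oracle for fractional packing [PST95]. We obtain, for each pair $i$, a distribution on such paths, with $\sum_ix_i\Pr[v\text{ lies on the path of pair }i]=\hat O(1)$ for every $v$.

For $j=1,\dots,k^*$ independently, choose pair $i$ with probability $x_i/F$, and choose a *main path* $Q_j$ from its distribution. Let $\Lambda_j=\Lambda(s_i)\cup\Lambda(t_i)$. For every $v\in Q_j$, draw $m$ independent copies of $\omega_v$, called *exits*. The *halo* $A_j$ is the union of $\Lambda_j$ and the footprints of these exits. Let $f_j=\Pi^\top1_{Q_j}+1_{\Lambda_j}$.

There is $\rho=\hat O(\epsilon)$ such that, for every $r$, each of $\Pr[r\in Q_j]$, $\mathbf Ef_j(r)$ and $\Pr[r\in A_j]$ is at most $\rho/k^*$.

Call $r$ *protected* if $\sum_jf_j(r)\ge\theta$, and let $U_0$ be the set of protected vertices. It contains all sets $\Lambda_j$. Since $\|\Pi f_j\|\le2\eta$, inequality (4) gives w.h.p.
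$$\|\Pi1_{U_0}\|\le\theta^{-1}\Big\|\sum_j\Pi f_j\Big\|=\hat O(\kappa^{-1/2}).\tag{5}$$

### 6.2 Step 2: Bounding the Obstructions

Let $W_j$ consist of two kinds of vertices:

- those lying in at least $c$ of the halos $A_1,\dots,A_{j-1}$;
- unprotected vertices lying in at least one of these halos.

Let $C_j$ consist of the spoiled vertices and all $v$ with $(\Pi1_{W_j})(v)>1/4$.

**Lemma 7.** *There is $\delta=\hat O(1/(\kappa\lambda))$ such that w.h.p., for all $j$,*
$$\Big\|\sum_{i\ge j}1_{Q_i}\cdot(1_{C_j}+2^{-m})\Big\|\le\delta.\tag{6}$$

**Proof.** For an unspoiled $v\in C_j$, one of the two kinds contributes more than $1/8$ to $(\Pi1_{W_j})(v)$. We treat them separately.

*The first kind.* Applying (4) to the exits of $Q_j$ gives $\|\Pi1_{A_j}\|=O(\lambda\eta)$ w.h.p. Replace by zero any increment below for which this fails.

Let $A^{(s)}$ be the set of vertices lying in at least $s$ halos. Expose the halos in order. At step $j$, take as increment $\Pi$ applied to the indicator of those vertices of $A_j$ that lie in at least $s-1$ earlier halos. Inequality (4) yields
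$$\|\Pi1_{A^{(s)}}\|\le2\rho\,\|\Pi1_{A^{(s-1)}}\|+O(\lambda^2\eta).$$
Since $\|\Pi1\|=\hat O(1)$, we get $\|\Pi1_{A^{(c)}}\|\le\hat O((2\rho)^c)+O(\lambda^2\eta)$.

The set of $v$ to which the first kind contributes more than $1/8$ has norm at most $8\|\Pi1_{A^{(c)}}\|$. It is determined by $A_1,\dots,A_{j-1}$, and so it is independent of $Q_j,\dots,Q_{k^*}$. By (4), its contribution to (6) is $\hat O((2\rho)^{c+1})+O(\lambda^2\eta)$.

*The second kind.* Fix the main paths. For an exit $\omega$ and a vertex $v$ on a main path, put
$$X_\omega(v)=\sum_{r\in\mathrm{fp}(\omega)\setminus U_0}\pi(v,r),$$
and let $X_\omega(v)=0$ for all other $v$. For $r\notin U_0$ we have $\pi(v,r)\le\sum_if_i(r)<\theta$, and the expected number of exits whose footprint contains $r$ is at most $m\theta$. So for some $\xi=\hat O(\theta)$ with $\xi\ge\theta$,
$$X_\omega(v)\le\xi,\qquad\sum_\omega\mathbf EX_\omega(v)\le\xi/4,\qquad\|X_\omega\|\le\eta.$$

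Let $B_s=\{v:\sum_\omega X_\omega(v)\ge2s\xi\}$, and expose the exits one at a time. A vertex of $B_{s+1}$ gains at least $\xi$ after its partial sum has reached $2s\xi$. Applying (4) to these gains gives
$$\xi\,\|1_{B_{s+1}}\|\le\tfrac{\xi}{2}\,\|1_{B_s}\|+O(\lambda\eta).$$
Take $s=\lfloor1/(16\xi)\rfloor$, which is at least $6\log\lambda$ for large $\kappa$. Then $\|1_{B_s}\|=O(\lambda^{-6})$. The set $B_s$ contains every main-path vertex to which the second kind contributes more than $1/8$.

W.h.p. each vertex lies on $O(\lambda)$ main paths. So the second kind, the spoiled vertices and the term $2^{-m}$ together contribute at most $\lambda^{-4}$ to (6). Finally,
$$(2\rho)^{c+1}=\frac{(\hat O(1)/\kappa)^{c+1}}{\lambda}=\hat O\Big(\frac1{\kappa\lambda}\Big).\qquad∎$$

### 6.3 Step 3: Building the Routes

We process $j=1,\dots,k^*/2$ in order, and control the detours by matrix multiplicative weights [AK07].

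For an edge $e$ of a residual graph, let $g_e=\Pi1_{\mathrm{fp}(e)}$. Let $g$ be the sum of $g_e$ over all residual edges used so far, and let $U$ be the union of $U_0$ and their footprints. Working on the range of $M$, define
$$\bar K(f)=M^{-1/2}K(f)M^{-1/2},\qquad\Phi=\operatorname{tr}e^{\bar K(g)/\eta}.$$
Iteration $j$ proceeds as follows.

1. Compute $B$, $Y$ and $H_U$. Halt if $\|1_B\|>\theta_0$.
2. Set $\ell(e)=\operatorname{tr}\big(e^{\bar K(g)/\eta}\bar K(g_e)\big)$. By (1), $\sum_e\operatorname{cap}(e)g_e=\hat O(1)$ pointwise, so $\operatorname{vol}(\ell)=\hat O(\Phi)$. The matrix $\sum_{e\ni y}\operatorname{cap}(e)1_{\mathrm{fp}(e)}(r)$ is local for the same reason as $\Pi$, and so is its product with $\Pi^\top$. Compute $\ell'$ by Lemma 5, with $D=\hat O(\Phi)$.
3. Call an exit of $Q_j$ *good* if it is legal, its footprint avoids $W_j$, and it ends in $Y$. Call $v\in Q_j$ *attached* if $v\notin C_j$ and $v$ has a good exit.
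4. Skip the iteration unless both ends of $Q_j$ are attached, and $\Lambda_j$ avoids all earlier halos and all sets $\mathrm{Res}(v)$.
5. Add to $H_U$ a new copy of each attached vertex, joined to the endpoint of its first good exit. Also join the copies of attached vertices that are consecutive on $Q_j$. All new edges have length $0$. Find a shortest path between the copies of the two ends of $Q_j$, and expand it into a route. Its edges in $H_U$ are its *detour edges*.

By (3), each exit of a vertex $v\notin C_j$ is good with probability at least $1-\frac18-\frac14-\frac18=\frac12$.

**Claim 1.** *W.h.p. the algorithm never halts in line 1.*

**Proof.** Condition on the first $j-1$ samples with their exits, and on the unordered multiset of the remaining pairs and main paths. This determines $U$, $\ell'$, $C_j$ and whether (6) holds at $j$. Under this conditioning, $Q_j$ is uniform among at least $k^*/2$ paths, and its exits are fresh. Suppose that (6) holds and $\|1_B\|\le\theta_0$.

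For an attached $v$, let $u_v$ be the endpoint of its first good exit. For any other $v\in Q_j$, draw $u_v$ from $\mu_v$ conditioned on $Y$. Given which vertices are attached, the $u_v$ are independent, and each has law at most $2\mu_v$.

The path found in line 5 has length at most $\sum\operatorname{dist}_{\ell'}(u_v,u_w)$, summed over the edges $vw$ of $Q_j$ that have an unattached end. A vertex $v$ is unattached with probability at most $1_{C_j}(v)+2^{-m}$. Averaging over $Q_j$, and using Lemma 6 and (6), the expected length is $\hat O(\lambda\delta\Phi/k^*)$.

By Lemma 5, the increment of $g$ has norm at most $\eta$. We now use the Golden–Thompson inequality, and $e^X\preceq I+2X$ for $0\preceq X\preceq I$. They show that $\Phi$ grows by at most $2/\eta$ times the length of the path. So in expectation $\Phi$ is multiplied by at most $1+\hat O(\lambda\delta)/(\eta k^*)$.

Stop the process at the first iteration in which one of our two suppositions fails. By Markov's inequality, w.h.p. at that time
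$$\|g\|\le\eta\ln\Phi\le\hat O(\lambda\delta)+O(\lambda\eta)=\hat O(1/\kappa).$$
Together with (5) and Lemma 4, this gives
$$\|1_B\|\le\eta+8\|\Pi1_{U_0}\|+8\|g\|=\hat O(\kappa^{-1/2})<\theta_0$$
for large $\kappa$. So the process can stop early only if (6) fails, and Lemma 7 finishes the proof. ∎

**Claim 2.** *The routes serve distinct pairs, and each vertex is occupied by at most $c$ of them.*

**Proof.** The pairs are distinct by line 4. Let the *main footprint* of route $j$ be the union of $\Lambda_j$ and the footprints of the first good exits of its attached vertices. It contains $N[v]$ for each attached $v$, lies in $A_j$, and avoids $W_j$. So a protected vertex lies in at most $c$ main footprints, and an unprotected vertex lies in at most one.

The footprints of detour edges avoid $U_0$, and are disjoint for different routes. Hence every vertex lies in the footprints of at most $\max\{c,2\}=c$ routes.

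Now consider a vertex $r$. If $r$ lies in no set $\mathrm{Res}(v)$, every route occupying it has $r$ in a footprint. Suppose instead that $r\in\mathrm{Res}(v')$. Routes consist of legal escape walks and of edges between unspoiled vertices, and their sets $\Lambda_j$ avoid $r$. So every route occupying $r$ has $v'$ in a footprint. In both cases there are at most $c$ such routes. ∎

It remains to count the routes. The pair chosen for $Q_j$ is independent of the earlier halos and of the samples in Section 5.1. The reasons for skipping iteration $j$ have the following probabilities.

- The set $\Lambda_j$ meets an earlier halo with probability $O(\rho)$. It meets some $\mathrm{Res}(v)$ with probability $O(\gamma)$, by (2).
- An anchor is spoiled with probability at most $\eta$, by Lemma 4.
- An anchor is unspoiled but lies in $C_j$ with probability $\hat O(\rho)$. This is Markov's inequality, since $W_j$ is contained in the earlier halos.
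- An anchor outside $C_j$ has no good exit with probability at most $2^{-m}$.

Each iteration therefore produces a route with probability at least $1/2$. With probability at least $1/3$, we obtain $k^*/8$ routes. Repeating the construction $O(\lambda)$ times proves Theorem 8. ∎

## A Proof of Theorem 7

Let $z=z(S)$, and let $q=\hat O(1)$, with $q\ge60/\alpha$, be a parameter fixed in Step 3. If $z\le Cq$ for a large constant $C$, a single label suffices. Assume otherwise.

Let $\partial(X)$ be the number of edges of $G[S]$ leaving $X$. Call $X$ *light* if $\mathrm{wt}(X)\le z/2$, and *heavy* otherwise. A light set has $\mathrm{wt}(X)\le\partial(X)/\alpha$. The two ports of a pair in the list are its *ends*.

We first construct labels that enforce a cut condition. We then show that this condition suffices for routing.

### Step 1: Reducing to a 3-Edge-Connected Graph

Orient each bridge away from its light side. We find a 2-edge-connected component to which all other parts are attached by bridges, each part having weight at most $1/\alpha$. Move the ports of each part to the vertex at which it is attached. The ports at one vertex will always share a label. So at most $c$ pairs have ends in a part, and we can connect them inside it or lead them over its bridge. We may thus assume that $G[S]$ is 2-edge-connected, with vertex weights at most $9/\alpha$.

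Let $R$ be an equivalence class of the relation "joined by three edge-disjoint paths". Call the components of $G[S]-R$ *pockets*. A pocket has exactly two edges to $R$. If it had three, one of its vertices would have three edge-disjoint paths to $R$, and would belong to $R$.

**Claim 3.** *For some class $R$, all pockets are light, and hence have weight at most $2/\alpha$.*

**Proof.** Take a minimal heavy set $X$ with $\partial(X)\le2$. Choose $u\in X$, incident to an edge leaving $X$ if $X\ne S$, and let $R$ be the class of $u$. Suppose a pocket $X'$ is heavy. The complements of $X$ and $X'$ have weight at most $2/\alpha$. So $X\cap X'$ is heavy, and it omits $u$. Moreover,
$$\partial(X\cap X')=\partial(X)+\partial(X')-\partial(X\cup X')-2|E(X\setminus X',X'\setminus X)|\le2.$$
This is clear if $X=S$. If $X\cup X'\ne S$, then $\partial(X\cup X')\ge2$. In the remaining case, the chosen edge at $u$ is counted by the last term. This contradicts the minimality of $X$. ∎

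Replace each pocket by an edge, to obtain a 3-edge-connected graph $\hat G$ on $R$ with maximum degree $4$. For $u\in R$, let $P(u)$ be the set of ports located at $u$ or in pockets adjacent to $u$. Let $\hat w(u)\le17/\alpha$ be its weight. Each port lies in one or two of these sets.

### Step 2: Constructing the Labels

Given a spanning tree of $\hat G$, partition it into subtrees called *pieces*. Start with singletons. Merge adjacent pieces as long as their union has weight at most $q$ and at most four tree edges leave it. At the end, a piece with at most two neighbors has weight more than $q$ together with any one neighbor.

**Claim 4.** *A subtree $Z$ that is left by $j$ tree edges meets at most $10j+10\hat w(Z)/q$ pieces.*

**Proof.** At least half of the pieces met by $Z$ have at most two neighbors met by $Z$. All but $5j$ of these lie in $Z$ together with all their neighbors. Each of the latter pieces, with one neighbor, accounts for weight more than $q$ inside $Z$. No piece is counted more than five times. ∎

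In particular, there are between $z/q$ and $20z/q$ pieces.

Choose $122$ *roots* in distinct pieces of one spanning tree. For each root, Edmonds' theorem gives three arc-disjoint spanning arborescences directed toward it, in the bidirected version of $\hat G$. For each of these $366$ trees, consider every ball of radius $131$ in the tree formed by its pieces. The union of the sets $P(u)$ over the vertices $u$ in such a ball is a label.

There are $O(z/q)$ labels, each has weight $O(q)$, and each port lies in $O(1)$ of them. Fix a list in which every label is met by at most $c$ pairs. Each label then contains at most $2c$ ends, and the list has at most $p=\lceil40cz/q\rceil$ ends.

**Claim 5.** *Every light set $X$ contains at most $c\,\partial(X)$ ends.*

**Proof.** Let $\hat X=X\cap R$. A pocket that meets $X$ and is not adjacent to $\hat X$ contributes at least two edges to $\partial(X)$, and at most $2c$ ends. So we may remove such pockets from $X$. Now every end in $X$ lies in $P(u)$ for some $u\in\hat X$.

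Let $b=\partial(X)$. At most $b$ edges of $\hat G$ leave $\hat X$. Each pocket adjacent to $\hat X$ and not contained in $X$ contributes its own edge to the cut. Hence
$$\hat w(\hat X)\le2\big(\mathrm{wt}(X)+2b/\alpha\big)\le6b/\alpha.$$
By Claim 4, the components of any spanning tree restricted to $\hat X$ meet at most $11b$ pieces, counted with multiplicity. A tree with $s$ nodes is covered by $1+s/132$ balls of radius $131$. So if one of our trees has $t$ components on $\hat X$, then $X$ contains at most $2c(t+b/12)$ ends.

Consider the three arborescences of a root $r$. Every component not containing $r$ has its own arc leaving $\hat X$. So one of the three has $t\le b/3+1_{r\in\hat X}$, and $X$ contains at most
$$\tfrac56cb+2c\cdot1_{r\in\hat X}$$
ends. This is at most $cb$ if $b\ge12$. If $b\le11$, then $\hat X$ meets at most $121$ pieces of the tree used to choose the roots, and we take a root $r\notin\hat X$. ∎

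### Step 3: Routing the Pairs

Replace each edge by $c$ parallel copies, and attach a pendant edge for each end. We seek edge-disjoint paths in this graph. Call a vertex set $X$ a *switch* if every pairing of edges leaving $X$, including pendant edges, can be efficiently routed by edge-disjoint paths inside $X$.

The next lemma is modeled on the clique-minor linkage lemma of Robertson and Seymour [RS95], with an expander in place of the clique. Its closure rule follows [FFP88], and its last step uses random walks in the manner of [BFU94].

**Lemma 8.** *Let $G'$ be a multigraph whose line graph has treewidth at least $p\operatorname{poly}\log p$. Replace its edges by $c\ge2$ copies, and attach at most $p$ pendant edges. Then we can efficiently find a switch with at least two vertices.*

We first complete the proof of Theorem 7. Let $G'$ be obtained from $G[S]$ by contractions, which preserve well-linkedness and Claim 5.

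If some vertex of $G'$ is heavy, then Claim 5 and Menger's theorem give edge-disjoint paths from all ends to that vertex. This routes the pairs.

Otherwise, take a tree decomposition of the line graph of $G'$. Assign each vertex of $G'$ to a bag containing all its edges, and take a centroid bag for these weights. Deleting its edges from $G'$ leaves only light components. So this bag has at least $\alpha z/2$ edges. For a suitable $q=c\operatorname{poly}\log(1/\gamma)/\alpha$, Lemma 8 applies, and we contract the resulting switch.

Eventually a heavy vertex appears. We route the pairs, and then expand the switches in reverse order.

**Proof of Lemma 8.** Let $J$ be a $d$-regular graph on $N$ vertices whose nontrivial eigenvalues are at most $d^{3/4}$ in absolute value. Let $\vartheta=\log^{-3}N$. We take $d=\operatorname{poly}\log p$ and $N=p\operatorname{poly}\log p$ large enough that $13p/N+4d^{-1/4}<\vartheta$. By Theorem 6, we find a model of $J$ in the line graph of the replicated graph. We identify the vertices of $J$ with their branch sets.

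We maintain a set $X$ that is left by at most $p$ edges and contains more than half of the branch sets. Initially $X=V(G')$. We either show that $X$ is a switch, or find another such set that is left by fewer edges.

Let $Z$ be the set of edges leaving $X$. We work in the graph whose nodes are the edges with an end in $X$, two nodes being adjacent if they share an end in $X$. Let $D$ initially consist of the branch sets not contained in $X$. At most $p$ of them meet $Z$. The others have no neighbor inside $X$, so by expansion there are at most $3p$ of them.

The set $D$ will grow. We repeatedly declare a branch set *bad* if more than $\vartheta d$ of its neighbors are bad or belong to $D$. A branch set that is neither bad nor in $D$ is *fresh*. As long as $|D|\le12p$, fewer than $p$ sets are bad. Otherwise the first $p$ bad sets would send more than $\vartheta dp$ edges into a set of size at most $13p$, contradicting the expander mixing lemma.

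A *fork* consists of a center node and two disjoint *prongs*. A prong is a branch set, called its *tip*, together with a possibly empty path joining the center to it. We maintain $t$ paths from $Z$ to centers of forks, such that:

- all paths and prongs are disjoint, and they avoid the fresh sets;
- all tips belong to $D$ and are not bad.

Suppose a path has just entered an otherwise untouched branch set that is not bad. We can then *open a fork*. Choose two fresh neighbors as tips. In a spanning tree of the branch set, take as center the median of the entry node and two nodes adjacent to the respective tips. Add the three branch sets to $D$.

While $t<|Z|$, let $\Omega$ be the union of all centers, prongs and fresh sets. The augmenting form of Menger's theorem gives one of two outcomes.

*Outcome 1: a separator between $Z$ and $\Omega$, consisting of one node from each path.* It avoids the fresh sets. Let $X'$ be the set of vertices of $X$ reachable from the fresh sets, inside $X$, without using the separator. Every edge leaving $X'$ belongs to the separator, and $X'$ contains all fresh sets. We restart with $X'$.

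*Outcome 2: $t+1$ disjoint paths from $Z$ that meet $\Omega$ only at their last nodes, and end at all $t$ centers and at one further node.* If that node lies in a fresh set, we open a fork there. Otherwise it lies on a prong. We extend its path along that prong, extend the path at the center along the other prong, and open forks in both tips. Afterwards we update the bad sets, and delete every fork that has a bad tip, together with its path.

An augmentation adds at most four sets to $D$. Each branch set serves as a tip at most once, so fewer than $p$ forks are deleted. Hence there are at most $2p$ augmentations, and $|D|\le12p$ throughout.

When $t=|Z|$, the edges of $Z$ are joined disjointly to distinct tips. It remains to route an arbitrary pairing of these tips by vertex-disjoint paths through fresh vertices of $J$.

Choose $\ell=O(\log N)$ so that an $\ell$-step random walk in $J$ ends at each vertex with probability at least $1/(2N)$. For each pair, choose a uniformly random vertex, and take $\ell$-step walks from both tips conditioned to end there. Each walk has law at most twice that of an unconditioned walk. So with probability at least $1-4\ell\vartheta\ge1/2$, both walks visit only fresh vertices after their start. Condition on this event.

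A fresh vertex has at most $\vartheta d$ neighbors in $D$. By induction on the step, unconditioned walks from all tips, killed on leaving the fresh vertices, put total mass at most $\vartheta$ on it at each step. Our walks therefore visit it at most $4\ell\vartheta$ times in expectation.

For any one pair, the probabilities of intersecting the other pairs thus sum to at most $8\ell^2\vartheta\le1/8$. The algorithmic Local Lemma [MT10], with each intersection event given twice its probability as its parameter, produces disjoint walks. So $X$ is a switch. ∎

## B Table of Parameters

| Parameter | Value | Role |
|---|---|---|
| $\lambda$ | $\log n$ | Order of the flow-cut gap |
| $\gamma$ | $\lambda^{-C_0}$ | Spread of escape walks; clusters have port weight at most $\gamma^{-2}$ |
| $\eta$ | $\lambda^{-10}$ | Norm of a single path |
| $\alpha$, $\beta$ | $1/\hat O(1)$ | Well-linkedness of clusters; expansion of small sets in $\Gamma$ |
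| $q$, $\Delta$ | $\hat O(1)$ | Weight of a piece; degree of $\Gamma$ |
| $t_0$, $t_1$ | $\hat O(1)$ | Half the length of the walk in a core; start of the old part |
| $\theta_0$ | $1/\hat O(1)$ | Norm of the set that the residual graph may omit |
| $\kappa$ | $(\log\log n)^{C_1}$ | Slack, chosen last |
| $\theta$ | $\kappa^{-1/2}$ | Threshold for protected vertices |
| $\epsilon$ | $\lambda^{-1/(c+1)}/\kappa$ | Sampling rate |
| $m$ | $\lceil6\log\lambda\rceil$ | Exits per vertex of a main path |
| $\delta$ | $\hat O(1/(\kappa\lambda))$ | Density of the obstructions |
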